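# The sharp order in the block-diagonal Kadison–Singer theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bownik's block-diagonal extension of the Marcus–Spielman–Srivastava theorem has error $2\sqrt{k\epsilon}+\epsilon$ for $k$ blocks of trace at most $\epsilon$. We prove that the optimal error has order $\sqrt{\epsilon\log(2+k\epsilon)}$ whenever this quantity is at most $1$. No assumption on ranks or dimensions is needed. The proof rests on a new discrepancy theorem for arbitrary Hermitian matrices, which contains both the higher-rank Kadison–Singer theorem and the rectangular matrix Spencer theorem. We also solve Bownik's problem on simultaneous Riesz selectors.

## 1. Introduction

We write $\|\cdot\|$ for the operator norm and $|\cdot|$ for the Euclidean or Frobenius norm. The letters $C,c$ denote positive absolute constants.

Consider independent, finitely valued, positive semidefinite random matrices $X_i=X_i^{(1)}\oplus\dots\oplus X_i^{(k)}$ with
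$$\sum_i\mathbb E X_i\preceq I,\qquad \operatorname{tr}X_i^{(j)}\le\epsilon\quad\text{almost surely}.$$
Let $M(k,\epsilon)$ be the least number such that every such finite family, in every dimension, satisfies $\|\sum X_i\|\le M(k,\epsilon)$ with positive probability. Extending [MSS], the main theorem of Bownik [B, Theorem 1.2] states that
$$M(k,\epsilon)\le 1+2\sqrt{k\epsilon}+\epsilon. \tag{1}$$

### Previous results

Later progress has been stated for the discrepancy $\operatorname{disc}(A)=\min_{s\in\{\pm1\}^n}\|\sum s_iA_i\|$ of Hermitian $d\times d$ matrices $A_1,\dots,A_n$. Suppose that $\|\sum A_i^2\|\le\sigma^2$ and $|A_i|\le F$. The best bounds I know are the following.

* Kyng, Luh and Song [KLS] proved $\operatorname{disc}\le4\sigma$ in rank one.
* Akbas and Sra [AS2] proved $\operatorname{disc}\le C(\sigma+F)$ in general. In rank $r$ this gives $C\sigma\sqrt r$.
* Kathuria [K2] proved $\operatorname{disc}\le C\sqrt{\epsilon\log 2r}$ when $A_i\succeq0$, $\sum A_i=I$, $\|A_i\|\le\epsilon$ and $\operatorname{rank}A_i\le r$.
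* If $\|A_i\|\le1$, then $\operatorname{disc}\le C\sqrt{n\log(2+d/n)}$. This matrix Spencer theorem is due to Akbas and Sra [AS1] in the square case and to Kathuria [K1] in general.

For the signing version of the block problem, [AS2] gives error $O(\sqrt\epsilon+\epsilon\sqrt k)$. If every block has rank at most $\varrho$, then [K2] gives $O(\sqrt{\epsilon\log 2k\varrho})$.

### New results

**Theorem A.** Let $k\ge1$, $\epsilon>0$ and $L=\log(2+k\min\{\epsilon,1\})$. Let $X_1,\dots,X_m$ be independent, finitely valued, positive semidefinite random matrices with $\sum\mathbb EX_i\preceq I$. Suppose that $\|X_i\|\le\epsilon$ and $|X_i|^2\le k\epsilon^2$ almost surely. Then, with positive probability,
$$\Big\|\sum_i(X_i-\mathbb EX_i)\Big\|\le C(\sqrt{\epsilon L}+\epsilon L).$$
In particular, $M(k,\epsilon)\le1+C(\sqrt{\epsilon L}+\epsilon L)$. Conversely, $M(k,\epsilon)\ge1+c\min\{1,\sqrt{\epsilon L}\}$ for $\epsilon\le1$. Hence
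$$M(k,\epsilon)-1\asymp\sqrt{\epsilon\log(2+k\epsilon)}\qquad\text{whenever }\ \epsilon\log(2+k\epsilon)\le1 .$$

Thus the error stays small for up to $e^{c/\epsilon}$ blocks of arbitrary rank. The bound (1) allows $c/\epsilon$ blocks, and [AS2] allows $c/\epsilon^2$. The result is new even for blocks of rank one. At $k\approx\epsilon^{-1}\log(1/\epsilon)$, both [AS2] and [K2] give $\sqrt{\epsilon\log(1/\epsilon)}$, whereas the true order is $\sqrt{\epsilon\log\log(1/\epsilon)}$.

The upper bound follows from two results that require no positivity.

**Theorem B.** If $A_1,\dots,A_n$ are Hermitian, $\|\sum A_i^2\|\le\sigma^2$ with $\sigma>0$, and $|A_i|\le F$ for all $i$, then
$$\operatorname{disc}(A)\le C\sigma\sqrt{\log(2+F^2/\sigma^2)} .$$

Up to constants, Theorem B contains all four bounds listed above. For matrix Spencer, take $\sigma^2=n$ and $F^2=d$. For arbitrary Hermitian matrices of rank at most $r$, take $F^2=r\sigma^2$. This gives $\operatorname{disc}\le C\sigma\sqrt{\log 2r}$ in place of $C\sigma\sqrt r$.

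**Theorem C.** Let $Z_1,\dots,Z_m$ be independent, finitely valued Hermitian random matrices with $\|\sum\mathbb EZ_i^2\|\le\sigma^2$. Suppose that $\|Z_i\|\le b$ and $|Z_i|\le F$ almost surely, where $b>0$. Put $L=\log(2+F^2/(\sigma^2+b^2))$. Then, with positive probability,
$$\Big\|\sum_i(Z_i-\mathbb EZ_i)\Big\|\le C(\sigma\sqrt L+bL).$$

Finally, a separate argument answers the Problem following [B, Corollary 4.8]. That corollary needs sets of size $Cm^2B/\delta^2$, and Bownik asks whether the factor $m^2$ is necessary.

**Theorem D.** Let $0<\delta<1$. For $1\le j\le m$, let $(u_i^{(j)})_{i\in I}$ be a unit-norm Bessel sequence with bound $B$. Given disjoint sets $J_g\subset I$ of size at least $32mB/\delta^2$, one can select one index from each so that all $m$ selected sequences have Riesz bounds $1\pm\delta$. For $B\ge2$, the order $mB/\delta^2$ is optimal.

The proofs are not algorithmic, and the constants in Theorems A–C are not optimized. I do not claim that Theorem A is sharp when $\epsilon L$ is large. The explicit bound (1) remains preferable when $k=O(1+\epsilon)$.

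### Method and credit

The rounding principle in Section 2 is due to Guo, Fang and Lu [GFL]. We prove it by the splitting argument of Karingula and Lovett [KL]. The idea of applying it to a Gaussian measure with a spectral barrier, analysed through a matrix-weighted Poincaré inequality, is due to Akbas and Sra [AS1, AS2]; see also [CE, BK].

There are two new ingredients. Lemma 5 shows that the barrier costs very little in two situations: on average over a trace, and for tall rectangular matrices. Section 4 decomposes an arbitrary family into pieces of these two kinds, in a way that depends on dual weights.

We use two standard facts.

* **Hargé's inequality [H].** Suppose a probability measure on $\mathbb R^n$ has an even log-concave density with respect to the standard Gaussian measure $\gamma$. Then the expectation of every convex function is at most its expectation under $\gamma$.
* **The Gaussian trace bound [T].** For symmetric $d\times d$ matrices with $\|\sum Z_i^2\|\le\sigma^2$, one has $\int\operatorname{tr}e^{t\sum x_iZ_i}\,d\gamma\le d\,e^{t^2\sigma^2/2}$.

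In Sections 2–4 all matrices are real. This loses nothing, since realification preserves operator norms and doubles squared Frobenius norms.

## 2. Rounding

**Lemma 1.** Let $\rho$ be a probability density on $\mathbb R^n\times\{0,1\}^p$ with finite first moment and mean $\bar\rho$. Let $v_1,\dots,v_m\in\mathbb R^n\times\{0\}$ satisfy $\|\rho(\cdot+6v_i)-\rho\|_{L^1}\le2/3$. Then $\bar\rho+\sum s_iv_i\in\operatorname{conv}\{\rho>0\}$ for some signs $s_i$.

*Proof.* We induct on $m$, for all $p$ at once. The case $m=0$ holds because, in finite dimensions, a probability measure carried by a convex set has its mean in that set.

For the inductive step, put $v=v_m$ and
$$\rho'(x,0)=\tfrac12\max_\pm\rho(x\pm3v),\qquad \rho'(x,1)=\tfrac12\min_\pm\rho(x\pm3v).$$
Sorting a pair of numbers is an $\ell_1$-contraction, so $\rho'$ satisfies the hypothesis for $v_1,\dots,v_{m-1}$. Its mean is $(\bar\rho,b)$, where
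$$b=\tfrac12-\tfrac14\|\rho(\cdot+6v)-\rho\|_{L^1}\ge\tfrac13 .$$

By induction, there is a point $z=\bar\rho+\sum_{i<m}s_iv_i$ with $(z,b)\in\operatorname{conv}\{\rho'>0\}$. Thus $z$ is a convex combination of points $x$ for which at least one of $x\pm3v$ lies in $\{\rho>0\}$, and both do for points of total weight $b$.

Consequently there is $a$ with $|a|\le1-b$ such that $z+3tv\in\operatorname{conv}\{\rho>0\}$ for all $t\in[a-b,a+b]$. This closed subinterval of $[-1,1]$ has length at least $2/3$, so it contains $1/3$ or $-1/3$. ∎

Let $K\subset\mathbb R^n$ be convex. Call a probability density *admissible* if it is even and $C^1$, vanishes outside $K$, and has finite first moment and integrable gradient.

**Lemma 2.** Suppose that for every probability vector $w\in\mathbb R^n$ some admissible $\rho$ satisfies $\sum w_i\|\partial_i\rho\|_{L^1}<2$. Then $18K$ meets $\{\pm1\}^n$.

*Proof.* The vectors that dominate $(\|\partial_i\rho\|_{L^1})_i$ coordinatewise, for some admissible $\rho$, form a convex set. If this set missed $(-\infty,2)^n$, a separating hyperplane would give a probability vector violating the hypothesis. So a single admissible $\rho$ has $\|\partial_i\rho\|_{L^1}<2$ for all $i$. Apply Lemma 1 with $v_i=e_i/18$. ∎

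## 3. The barrier

Fix $r\ge2$ and put $g(t)=1/(1-t)$. Choose a smooth $\theta:\mathbb R\to[0,1]$ that equals $0$ for $t\le1/4$ and $1$ for $t\ge1/3$. Define $\psi$ on $(-\infty,1)$ by $\psi''=\theta g^2$ and $\psi=0$ on $(-\infty,1/4]$. For a symmetric matrix $X$ of any size, set
$$V(X)=\frac4r\operatorname{tr}X^2+16r\operatorname{tr}\big(\psi(X)+\psi(-X)\big)\quad\text{if }\|X\|<1,$$
and $V(X)=+\infty$ otherwise. The function $V$ is even and convex.

Write $h[a,b]$ for the divided difference of $h$. In an eigenbasis of $X$ with eigenvalues $\lambda_a$, the standard derivative formulas are
$$(Dh(X)[H])_{ab}=h[\lambda_a,\lambda_b]H_{ab},\qquad D^2(\operatorname{tr}h)(X)[H,H]=\sum_{a,b}h'[\lambda_a,\lambda_b]H_{ab}^2 .$$

For $a,b\in(-1,1)$ we have
$$\tfrac14g(a)g(b)\mathbf 1_{\max(a,b)>1/2}\le\psi'[a,b]\le g(a)g(b)\mathbf 1_{\max(a,b)>1/4}. \tag{2}$$
Indeed, $g'=g^2$ and $g[a,b]=g(a)g(b)$. By symmetry, the only case that needs checking is the lower bound with $a>1/2$ and $b<1/3$. There $\int_b^a\theta g^2\ge g(a)-\frac32\ge\frac14(g(a)-g(b))$.

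On the open unit ball, $e^{-V(X)}$ equals $\det(I-X^2)^{16r}$ times a function that is smooth up to the boundary. Hence $e^{-V}$ is $C^2$ on the space of symmetric matrices. Also, $e^{-V(X)}(1-\|X\|)^{-2}\to0$ as $\|X\|\uparrow1$.

For the rest of this section, let $B_1,\dots,B_n$ be symmetric with
$$\Big\|\sum B_i^2\Big\|\le\sigma^2,\qquad 0<\sigma\le1/250 .$$
Put $X=\sum x_iB_i$ and $U(x)=|x|^2/2+V(X)$. Let $\mathbb E$ denote expectation for the even density $\rho\propto e^{-U}$. Since $\int\partial_i^2\rho=0$,
$$\|\partial_i\rho\|_{L^1}^2\le\mathbb E(\partial_iU)^2=\mathbb E\,\partial_i^2U=1+\mathbb E\,D^2V(X)[B_i,B_i]. \tag{3}$$
We have $\mathbb EX=0$. Hargé's inequality, applied to $|Xv|^2$, gives $\mathbb EX^2\preceq\sigma^2I$.

Put $G=(I-X)^{-1}$. Let $W$ be the positive definite operator $H\mapsto GHG$ on all square matrices of the same size as $X$. For a matrix-valued function $f$, write
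$$\|f\|_W^2=\mathbb E|G^{1/2}fG^{1/2}|^2,\qquad \|\nabla f\|_W^2=\sum_i\|\partial_if\|_W^2 .$$
Below, $f$ is always a smooth function of $X$ on the closed unit ball, and $H$ denotes a constant matrix. Neither needs to be symmetric unless we say so.

**Lemma 3.** $\min_H\|f-H\|_W^2\le2\|\nabla f\|_W^2$.

*Proof.* Put $\mathcal M=e^{-U}W$. It suffices to prove the inequality with the integrals restricted to the smooth, bounded, convex domain $\Omega=\{U<t\}$, and then let $t\to\infty$.

Let $\lambda$ be the first positive Neumann eigenvalue of $u\mapsto-\sum_i\mathcal M^{-1}\partial_i(\mathcal M\partial_iu)$ on $\Omega$, with eigenfunction $u$. We must show that $\lambda\ge1/2$. The principal part of this operator is $-\Delta$, so $u$ is smooth up to the boundary. Write $u_i=\partial_iu$.

Differentiate the eigenvalue equation in $x_j$, pair it with $\mathcal Mu_j$, and integrate by parts. This gives
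$$\begin{aligned}\lambda\int_\Omega\sum_j\langle u_j,\mathcal Mu_j\rangle={}&\int_\Omega\sum_{i,j}\langle u_{ij},\mathcal Mu_{ij}\rangle-\int_{\partial\Omega}\sum_j\langle u_j,\mathcal M\partial_\nu u_j\rangle\\&-\int_\Omega\sum_{i,j}\langle u_j,\mathcal M\,\partial_j(\mathcal M^{-1}\partial_i\mathcal M)\,u_i\rangle .\end{aligned}$$
The first term is nonnegative. Differentiating $\partial_\nu u=0$ tangentially shows that the second term, with its sign, equals $\int_{\partial\Omega}\sum_{\alpha,\beta}\mathcal M_{\alpha\beta}\,\mathrm{II}(\nabla u^\alpha,\nabla u^\beta)$. Here $u^\alpha$ are the entries of $u$ and $\mathrm{II}$ is the second fundamental form. By convexity, this term is also nonnegative.

For the third term, note that $W^{-1}(\partial_iW)H=B_iGH+HGB_i$. Put
$$v_i=G^{1/2}u_iG^{1/2},\qquad E_i=G^{1/2}B_iG^{1/2},\qquad Q(v)=\sum_{i,j}\langle E_iv_j,E_jv_i\rangle .$$
The third integrand, with its sign, is $e^{-U}$ times
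$$\sum_{i,j}\partial_{ij}U\,\langle v_i,v_j\rangle-Q(v)-Q(v^T), \tag{4}$$
where $v^T=(v_i^T)_i$. It remains to show that (4) is at least $\frac12\sum|v_i|^2$.

Let $P=\mathbf 1_{X\le1/2}$, and split $E_i=E_i'+E_i''$ with $E_i'=PE_iP$. Put
$$a=\Big|\sum_i E_i'\otimes v_i\Big|,\qquad b=\Big|\sum_i E_i''\otimes v_i\Big| .$$
For any two families of matrices $S_i,S_i'$,
$$\Big|\sum_{i,j}\langle S_iv_j,S_j'v_i\rangle\Big|\le\Big|\sum_i S_i\otimes v_i\Big|\,\Big|\sum_j S_j'\otimes v_j\Big| .$$
This is Cauchy–Schwarz: if $T,T'$ are the two tensors on the right, the sum on the left is $\sum T_{pstq}T'_{ptsq}$.

Since $\|PG\|\le2$, we also have
$$\Big|\sum_{i,j}\langle E_i'v_j,E_j'v_i\rangle\Big|\le\sum_{i,j}|E_i'v_j|^2\le4\sigma^2\sum_j|v_j|^2 .$$
Therefore each of $Q(v)$ and $Q(v^T)$ is at most
$$4\sigma^2\sum|v_j|^2+2ab+b^2\le4\sigma^2\sum|v_j|^2+a^2/r+2rb^2 .$$

On the other hand, (2) and $\|PG\|\le2$ give, for $\xi\in\mathbb R^n$,
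$$\langle\xi,\nabla^2U\,\xi\rangle\ge|\xi|^2+\frac2r\Big|\sum\xi_iE_i'\Big|^2+4r\Big|\sum\xi_iE_i''\Big|^2 .$$
Apply this to each matrix entry of $(v_i)_i$ and sum. The first term of (4) is then at least $\sum|v_i|^2+2a^2/r+4rb^2$. So (4) is at least $(1-8\sigma^2)\sum|v_i|^2\ge\frac12\sum|v_i|^2$. ∎

**Lemma 4.** We have $\|H\|_W\le2|H|$ and $\|f\|_W\le2|\mathbb Ef|+8\|\nabla f\|_W$.

*Proof.* Let $T$ be the largest eigenvalue of $\mathbb EW$, with unit eigenvector $H$. Testing $\mathbb EW$ on matrices $vv^T$ shows that $\|\mathbb EG\|\le\sqrt T$. For $f_0=W^{-1}H=(I-X)H(I-X)$ we have
$$\min_{H'}\|f_0-H'\|_W^2=\mathbb E\langle H,f_0\rangle-\frac1T=1+\mathbb E\langle XH,HX\rangle-\frac1T\ge1-\sigma^2-\frac1T .$$

Next, $\partial_if_0=-B_iH(I-X)-(I-X)HB_i$. Since $I-X\preceq2I$,
$$\sum_i\|B_iH(I-X)\|_W^2\le2\sum_i\mathbb E|G^{1/2}B_iH|^2\le2\sigma^2\sqrt T .$$
The other summand obeys the same bound, so $\|\nabla f_0\|_W^2\le8\sigma^2\sqrt T$. Lemma 3 now gives
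$$1-\sigma^2-1/T\le16\sigma^2\sqrt T,$$
which excludes $T=4$.

The same argument applies to the family $(tB_i)$ for every $t\in[0,1]$. The corresponding number $T(t)$ is continuous by dominated convergence, and $T(0)=1$. Hence $T<4$, which is the first claim.

For the second claim, let $H$ be the minimizer in Lemma 3. Since $G\succeq I/2$, we have $|\mathbb Ef-H|\le2\|f-H\|_W$. Thus
$$\|f\|_W\le\|f-H\|_W+2|H|\le5\|f-H\|_W+2|\mathbb Ef| .$$
Lemma 3 and $5\sqrt2<8$ finish the proof. ∎

Now suppose that the $B_i$ have a common block-diagonal structure. Let $Z=\sum x_iZ_i$ be one diagonal block of $X$, of size $d'$, and let $\Pi=\mathbf 1_{Z>1/4}$. Lemma 4 applies to functions with values in this block, extended by zero.

**Lemma 5.** The following hold for matrices in this block.

(a) If $H$ is symmetric, then $\mathbb E\,D^2V(Z)[H,H]\le\frac8r|H|^2+64r\|\Pi H\|_W^2$.

(b) If $H_1,\dots,H_n$ are symmetric, then $\sum_i\|\Pi H_i\|_W^2\le36\,d'e^{-1/(128\sigma^2)}\,\|\sum_iH_i^2\|$.

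(c) If $\|\sum_{i,j}Z_jZ_i^2Z_j\|\le\tau^2$, then $\|\Pi H\|_W\le2^{13}\tau|H|$ for every $H$.

*Proof.* (a) By (2), $\mathbb E\,D^2(\operatorname{tr}\psi)(Z)[H,H]\le2\|\Pi H\|_W^2$. The term with $\psi(-Z)$ has the same expectation because $\rho$ is even.

(b) Work in an eigenbasis of $Z$, and write $g_a=g(\lambda_a)$. Since $g$ is increasing, for all symmetric $H_i$ and all $t$,
$$\sum_i\ \sum_{\max(\lambda_a,\lambda_b)>t}g_ag_b(H_i)_{ab}^2\le2\Big\|\sum_i H_i^2\Big\|\sum_{\lambda_a>t}g_a^2 . \tag{5}$$

Choose a smooth $\chi:\mathbb R\to[0,1]$ with $|\chi'|\le9$ that equals $0$ for $t\le1/8$ and $1$ for $t\ge1/4$. Put
$$f=\chi(Z),\qquad S=\|f\|_W^2=\mathbb E\sum_ag_a^2\chi(\lambda_a)^2,\qquad N=\mathbb E\,\#\{a:\lambda_a>1/8\}.$$
Then $|\mathbb Ef|^2\le N$. Inequality (5) with $t=1/8$ and $H_i=Z_i$, together with $g(1/4)^2\le2$, gives
$$\|\nabla f\|_W^2\le162\sigma^2(S+2N).$$
By Lemma 4,
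$$S\le8N+128\cdot162\,\sigma^2(S+2N)\le8N+\tfrac12(S+2N).$$
Since $S$ is finite, $S\le18N$.

Hargé's inequality and the Gaussian trace bound, with $t=1/(8\sigma^2)$, give
$$N\le e^{-t/8}\,\mathbb E\operatorname{tr}e^{tZ}\le d'e^{-1/(128\sigma^2)}.$$
Finally, (5) with $t=1/4$ gives $\sum\|\Pi H_i\|_W^2\le2S\|\sum H_i^2\|$.

(c) Put $J=\mathbb EZ^2$, so that $\|J\|\le\sigma^2$, and let $f=(Z^2-J)H$. Both $f$ and $\partial_if=(Z_iZ+ZZ_i)H$ have mean zero. The second derivatives of $f$ are constant. Repeated use of Lemma 4 gives
$$\|f\|_W\le8\cdot8\cdot2\Big(\sum_{i,j}|(Z_iZ_j+Z_jZ_i)H|^2\Big)^{1/2}\le256\tau|H| .$$

Let $\kappa=\sup_{|H|=1}\|\Pi H\|_W$, which is at most $2$. The matrices $\Pi$, $Z$ and $(I-Z)^{-1}$ commute, and $Z^2\succeq\frac1{16}I$ on the range of $\Pi$. So for $|H|=1$,
$$\tfrac1{16}\|\Pi H\|_W\le\|\Pi Z^2H\|_W\le\|f\|_W+\|\Pi JH\|_W\le256\tau+\sigma^2\kappa .$$
Take the supremum over $H$ and use $\sigma^2\le1/32$. ∎

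## 4. Proof of Theorem B

Normalize so that $\sum A_i^2\preceq I$, and put $r=2+F^2$. Let $d$ be the dimension. Let $\eta=c/\sqrt{\log r}$, with $c$ a small absolute constant. We verify the hypothesis of Lemma 2 for
$$K=\Big\{x\in\mathbb R^n:\Big\|\sum x_iA_i\Big\|\le5/\eta\Big\}.$$
This gives $\operatorname{disc}(A)\le90/\eta$, as required. Fix a probability vector $w$.

**Step 1: a matrix adapted to $w$.** The positive map $\Phi(H)=\sum A_iHA_i$ does not increase the trace of positive semidefinite matrices. Define
$$D_0=\sum_iw_iA_i^2+\frac rdI,\qquad D=\sum_{j\ge0}2^{-j}\Phi^j(D_0).$$
Then $D$ is positive definite, and
$$\sum_iw_iA_i^2\preceq D,\qquad\operatorname{tr}D\le4r,\qquad\Phi(D)\preceq2D. \tag{6}$$

Put $q=r^2\ge4$. For $\ell\in\mathbb Z$, let $P_\ell$ be the spectral projection of $D$ for the interval $[q^\ell,q^{\ell+1})$. Only finitely many of these are nonzero. Set
$$Q_\ell=P_\ell+P_{\ell+1},\qquad R_\ell=\sum_{j\le\ell-2}P_j,\qquad Y_i=\sum_\ell R_\ell A_iP_\ell .$$
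Separating the block-tridiagonal part of $A_i$ from the rest gives
$$A_i=\sum_{\ell\text{ even}}Q_\ell A_iQ_\ell+\sum_{\ell\text{ odd}}Q_\ell A_iQ_\ell-\sum_\ell P_\ell A_iP_\ell+Y_i+Y_i^T. \tag{7}$$

**Step 2: the part near the diagonal.** Let $A_i^{(\ell)}$ be the compression of $A_i$ to the range of $Q_\ell$, and let $d_\ell=\operatorname{rank}Q_\ell$. By (6),
$$\sum_\ell d_\ell\Big\|\sum_iw_i(A_i^{(\ell)})^2\Big\|\le\sum_\ell d_\ell\, q^{\ell+2}\le2q^2\operatorname{tr}D\le8r^5. \tag{8}$$

**Step 3: the part far from the diagonal.** Since $P_\ell\preceq q^{-\ell}D$, (6) gives
$$\sum_iY_iY_i^T=\sum_\ell R_\ell\Phi(P_\ell)R_\ell\preceq2\sum_\ell q^{-\ell}DR_\ell\preceq\frac4qI .$$
The last inequality holds because, on the range of $P_j$, the sum is at most $2q^{j+1}\sum_{\ell\ge j+2}q^{-\ell}=2/(q-1)$.

The expression $\|\sum S_i^TS_i\|^{1/2}$ is a norm on families $(S_i)$. It is at most $1$ for $(A_i)$, for each of the three block-diagonal families in (7), and for $(Y_i^T)$. Hence $\sum Y_i^TY_i\preceq25I$. For
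$$\hat Y_i=\begin{pmatrix}0&Y_i\\Y_i^T&0\end{pmatrix}$$
it follows that
$$\sum_i\hat Y_i^2\preceq\frac4qI\oplus25I,\qquad\sum_{i,j}\hat Y_j\hat Y_i^2\hat Y_j\preceq\frac{100}{r^2}I. \tag{9}$$

**Step 4: the density.** Apply Section 3 to
$$B_i=\eta\Big(\hat Y_i\oplus\bigoplus_\ell A_i^{(\ell)}\Big),\qquad\sigma=5\eta\le1/250 .$$
Where $\rho(x)>0$, we have $\|\sum x_iY_i\|<1/\eta$ and $\|\sum x_iA_i^{(\ell)}\|<1/\eta$ for every $\ell$. By (7), such an $x$ lies in $K$. So $\rho$ is admissible.

Counting the blocks $P_jA_iP_\ell$ shows that $|\hat Y_i|^2\le r$ and $|B_i|^2\le2\eta^2r$. Apply Lemma 5(a) to every diagonal block. Then use Lemma 5(c) and (9) on the first block. On the other blocks use Lemma 5(b), with $H_i=\eta\sqrt{w_i}A_i^{(\ell)}$, and (8). We obtain
$$\begin{aligned}\sum_iw_i\,\mathbb E\,D^2V(X)[B_i,B_i]&\le16\eta^2+64r\Big(2^{26}\,\frac{100\eta^4}{r^2}\,\eta^2r+36\,e^{-1/(3200\eta^2)}\,8\eta^2r^5\Big)\\&\le C\eta^2\big(1+r^6e^{-1/(3200\eta^2)}\big).\end{aligned}$$
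For small $c$, this is at most $1$ for all $r\ge2$. By (3) and Cauchy–Schwarz, $\sum w_i\|\partial_i\rho\|_{L^1}\le\sqrt2<2$. ∎

## 5. Proofs of Theorems C and A

*Proof of Theorem C.* We use repeated halving, as in [B, Section 5]. Scale so that $b=1$, and put $v=\sigma^2+1$.

Replace the law of each $Z_i$ by the uniform law on a list of $2^N$ points of its support, with repetitions allowed. For large $N$, this can be done so that $\sum\mathbb EZ_i$ and $\sum\mathbb EZ_i^2$ each change by at most $1$ in norm. The claimed bound absorbs this error.

Write $\hat Z=Z\oplus Z^2$. We halve all the lists repeatedly. When they have length $2^j$, put
$$S_j=2^{-j}\sum\hat Z,\qquad V_j=2^{-j}\sum Z^2,\qquad v_j=\max\{v,\|V_j\|\},$$
where the sums run over all entries of all lists.

For $j\ge1$, pair the entries within each list. To a pair $(Z,Z')$ associate the matrix $A=2^{-j}(\hat Z-\hat Z')$. A choice of signs specifies which entry of each pair to keep, and then $S_{j-1}-S_j=\sum\pm A$. Since $\|Z\|\le1$,
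$$\sum A^2\preceq2^{1-j}(V_j\oplus V_j)\preceq2^{1-j}v_jI,\qquad|A|^2\le8\cdot4^{-j}F^2 .$$
The ratio of $8\cdot4^{-j}F^2$ to $2^{1-j}v_j$ is at most $2F^2/v$. So Theorem B provides signs with
$$\|S_{j-1}-S_j\|\le C\sqrt{2^{-j}v_jL}.$$

Let $\Delta=\max_j\|S_j-S_N\|$. Since $\|V_N\|\le v$, we have $v_j\le v+\Delta$. Summing over $j$ gives $\Delta\le C\sqrt{(v+\Delta)L}$, and hence $\Delta\le C(\sigma\sqrt L+L)$. The final lists have length one and specify an outcome of positive probability. ∎

*Proof of Theorem A.* For the upper bound, note that $X_i^2\preceq\epsilon X_i$. Apply Theorem C with $\sigma^2=\epsilon$, $b=\epsilon$ and $F^2=k\epsilon^2$. A positive semidefinite block of trace at most $\epsilon$ has operator norm and Frobenius norm at most $\epsilon$, so the bound on $M(k,\epsilon)$ follows.

For the lower bound we adapt two standard discrepancy examples. Let $\epsilon\le1$ and $n=\lceil2/\epsilon\rceil\le3/\epsilon$. Let $s_1,\dots,s_n$ be independent uniform signs.

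*First example.* Use a single nonzero block, with orthonormal basis $e_0,\dots,e_n$. For $1\le i\le n$, take the random matrix $\frac1n(e_0+s_ie_i)(e_0+s_ie_i)^T$ and $n-1$ deterministic copies of $\frac1ne_ie_i^T$. The expectations sum to $I$, and every outcome has norm
$$\Big\|I+\frac1n\sum_is_i(e_0e_i^T+e_ie_0^T)\Big\|=1+n^{-1/2}.$$
This proves the lower bound when $k<11n$, since $L$ is then bounded.

*Second example.* Let $k\ge11n$ and $p=\min\{n,\lfloor\log_{11}(k/n)\rfloor\}$. Split $\{1,\dots,n\}$ into $p$ parts, each of size at least $n/(2p)$. By the Paley–Zygmund inequality, a sum of $h$ independent signs is at least $\sqrt h/2$ with probability at least $3/32>1/11$. So for fixed $s$ and uniform $a\in\{\pm1\}^n$,
$$\mathbb P\big(\langle a,s\rangle\ge\sqrt{np/8}\big)\ge11^{-p}\ge n/k .$$
Since $2^n(1-n/k)^k<1$, there are $a_1,\dots,a_k\in\{\pm1\}^n$ with $\max_j\langle a_j,s\rangle\ge\sqrt{np/8}$ for every $s$.

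Take the scalar blocks $X_i^{(j)}=(1+s_ia_{ji})/n$. They satisfy the hypotheses, and every outcome has norm at least
$$1+\sqrt{p/(8n)}\ge1+c\min\{1,\sqrt{\epsilon L}\}.\qquad∎$$

The centered versions of these examples also show that Theorem B is optimal, up to a constant, as a function of $\sigma$ and $F$.

## 6. Proof of Theorem D

The mixed characteristic polynomial is
$$\mu[X_1,\dots,X_n](\zeta)=\prod_g(1-\partial_{z_g})\det\Big(\zeta I+\sum_g z_gX_g\Big)\Big|_{z=0}.$$
We use the following consequence of [B, Lemmas 2.3, 2.5, 2.7 and Theorem 2.14]. Let the $X_g$ be independent, finitely valued, positive semidefinite and block diagonal, with $k$ blocks of trace exactly $B$. Then some outcome satisfies
$$\Big\|\sum_gX_g\Big\|\le\operatorname{maxroot}\big(\mathbb E\,\mu[X_1,\dots,X_n]\big)-(k-1)B. \tag{10}$$

**Reduction to a polynomial.** By shrinking the sets and using compactness, we may assume that $I$ is the union of $n$ sets $J_g$ of size $R=\lceil32mB/\delta^2\rceil$.

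Let $k=2m$, and let $N_1,\dots,N_k$ be the matrices $\pm(\Gamma_j-I)$, where $\Gamma_j$ is the Gram matrix of the $j$th sequence. Each $N_j$ has zero diagonal and satisfies $\|N_j\|\le B$ and $(N_j^2)_{ii}\le B$. We need a selector on which the principal submatrix of every $N_j$ is at most $\delta I$.

Write $BI+N_j$ as the Gram matrix of vectors $v_i^{(j)}$. Put $T_i=\bigoplus_jv_i^{(j)}v_i^{(j)*}$, a matrix of size $d$, say. Let the $X_g$ be independent, with $X_g=T_i$ for a uniformly random $i\in J_g$.

For $Z=\operatorname{diag}(z_i)$, we have, modulo the squares $z_i^2$,
$$\det(I-Z(BI+N_j))\equiv\det(I-ZN_j)\prod_i(1-Bz_i).$$
Use Sylvester's determinant identity, substitute $-\zeta z$ for $z$, and average over the selector. This gives
$$\mathbb E\,\mu(\zeta)=\zeta^{d-n}\prod_g(\zeta-kB+\partial_{y_g})P(y)\Big|_{y=0},\qquad P(y)=\prod_j\det(I-YN_j/R),$$
where $Y$ is diagonal with entry $y_g$ on $J_g$. By (10), it suffices to prove
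$$\prod_g(x+\partial_{y_g})P\,\Big|_{y=0}>0\qquad\text{for all }x\ge\delta. \tag{11}$$
Indeed, (10) then gives $\|\sum X_g\|\le B+\delta$ for some selector.

**A barrier argument on a box.** We adapt the barrier method of [MSS]. Put $a=4/\delta$, so that $a\le R/(2B)$. Call a polynomial $Q$ *good* if:

* it is real stable, that is, real and nonzero whenever all variables lie in the open upper half-plane;
* it is positive on the box where all variables lie in $[-a,a]$;
* the functions $\varphi_h=\partial_hQ/Q$ satisfy $|\varphi_h|\le\delta/2$ on this box.

Suppose $Q$ has the first two properties. Then $\operatorname{Im}\varphi_h\le0$ on the product of upper half-planes. Fix all variables but $t=y_g$ in $[-a,a]$. By the partial fraction form of rational Pick functions,
$$\varphi_h(t)=\alpha-\beta t-\sum_l\frac{c_l}{\lambda_l-t},\qquad\beta,c_l\ge0,\quad\lambda_l\in\mathbb R\setminus[-a,a].$$
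So $\varphi_h$ is nonincreasing in each variable on the box. Since $0<\lambda_l(\lambda_l-a)\le2\lambda_l^2$, we also have
$$\varphi_h(a)\le\varphi_h(0)+\tfrac a2\varphi_h'(0). \tag{12}$$

We check that $P$ is good. It is real stable because $Y^{-1}-N_j/R$ has negative definite imaginary part when all $\operatorname{Im}y_g>0$. It is positive on the box because $\|YN_j/R\|\le1/2$ there. At the two corners $y=\pm(a,\dots,a)$, the zero diagonals of the $N_j$ give
$$|\varphi_g|=\frac a{R^2}\sum_j\sum_{i\in J_g}\big(N_j^2(I\mp aN_j/R)^{-1}\big)_{ii}\le\frac{2akB}R\le\frac\delta2 .$$
Monotonicity extends this bound to the whole box.

Next, let $Q$ be good and $x\ge\delta$. We claim that $\tilde Q=(x+\partial_g)Q|_{y_g=0}$ is good. It is positive on the box because $x+\varphi_g\ge\delta/2=2/a$. It is real stable by the standard closure properties used in [MSS]. Its logarithmic derivatives are
$$\Big(\varphi_h+\frac{\partial_g\varphi_h}{x+\varphi_g}\Big)\Big|_{y_g=0}.$$
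By (12), these lie between $\varphi_h|_{y_g=a}$ and $\varphi_h|_{y_g=0}$, which proves the claim. Eliminating the variables one at a time proves (11).

**Optimality.** Let $b=\lfloor B/2\rfloor$ and $h=\lceil\delta^{-2}\rceil-1$. Take two sets $J_1,J_2$, each divided into $m$ pieces of size $bh$ indexed by $\mathbb Z/m$.

The $j$th sequence lives in $(\mathbb C^h)^{\oplus m}$. Piece $t$ of $J_1$ consists of $b$ copies of the standard basis of the $t$th summand. Piece $t+j$ of $J_2$ consists of $b$ copies of the Fourier basis of the same summand. Each sequence has Bessel bound $2b\le B$.

Every pair in $J_1\times J_2$ has inner product of modulus $h^{-1/2}>\delta$ in one of the sequences. So no selector works, although the sets have size $mbh\ge mB/(8\delta^2)$. ∎
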